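# Universal regular homomorphisms need not exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** Murre asked whether the algebraically trivial cycles of a given codimension on a smooth projective variety always admit a universal regular homomorphism to an abelian variety. We show that they do not. On the product of a very general quintic threefold and a very general curve of genus at least three, one-cycles admit surjective regular homomorphisms to abelian varieties of arbitrarily large dimension. The proof also shows that the Abel–Jacobi image of a very general hypersurface of degree $d\ge5$ in $\mathbb P^4$ is a free abelian group. For $d\geq 6$ it is therefore zero, as Griffiths and Harris conjectured.

## 1. Introduction

Let $X$ be a smooth projective variety over an algebraically closed field $k$. Let $A^r(X)\subset CH^r(X)$ be the group of algebraically trivial classes of codimension $r$. Following Samuel [Sa], a homomorphism $\phi:A^r(X)\to A(k)$ to an abelian variety is *regular* if, for every smooth connected pointed variety $(T,t_0)$ and every $Z\in CH^r(T\times X)$, the map
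$$t\longmapsto \phi(Z_t-Z_{t_0})$$
is a morphism $T\to A$. It is *universal* if every regular homomorphism factors through it by a unique homomorphism of abelian varieties. Its target is then called the *algebraic representative* of $A^r(X)$.

**Question** (Murre [GMV, p. 132]). Does a universal regular homomorphism always exist?

The question is recorded as open in [Su, Question 3.2] and in the introduction of [ACV].

### Previous results

The answer is yes for $r=1$ and $r=\dim X$, by the theory of the Picard and Albanese varieties. Murre [Mu] proved it for $r=2$, using the Merkurjev–Suslin theorem; see [Ka] for a correction. Over $\mathbb C$, the universal map in these three cases is the Abel–Jacobi map onto its image.

For arbitrary $r$, Walker [Wa] lifted the Abel–Jacobi map on $A^r(X)$ along an isogeny. Ottem and Suzuki [OS] showed that this isogeny can be nontrivial, so the Abel–Jacobi map is not always universal. On their fourfold a universal regular homomorphism still exists, namely Walker's map. Suzuki asked whether Walker's map is always universal [Su, Question 3.1]. An older conjecture predicts that regular homomorphisms detect no more than the Abel–Jacobi map, up to isogeny; see [Kl, p. 447], as recalled in [HP, §1].

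### New results

We answer both questions negatively and disprove this conjecture.

**Theorem A.** *Let $Y\subset\mathbb P^4_{\mathbb C}$ be a quintic threefold and $C$ a smooth projective complex curve of genus $g\geq3$, with Jacobian $J$. Assume that the point $(Y,C)$ of $\mathbb P^{125}\times M_g$ lies on no proper closed subvariety defined over $\mathbb Q$. Then for every $m\geq1$ there is a regular homomorphism*
$$\Phi_m:A^3(C\times Y)\longrightarrow J^m(\mathbb C)$$
*which is surjective, even on the kernel of Walker's map. In particular, $A^3(C\times Y)$ has no universal regular homomorphism.*

Thus the known existence theorems are optimal.

**Corollary.** *Let $1\le r\le n$. Every smooth projective complex $n$-fold has a universal regular homomorphism in codimension $r$ if and only if $r\in\{1,2,n\}$.*

Theorem A follows from two independent results. The first constructs regular homomorphisms.

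Let $Y$ be any smooth projective complex variety. Let $J_h^{2p-1}(Y)$ be the subtorus of the intermediate Jacobian $J^{2p-1}(Y)$ attached to the largest rational Hodge substructure contained in $H^{p,p-1}\oplus H^{p-1,p}$. Call a homomorphism $\lambda:CH^p(Y)\to\mathbb Z$ *admissible* if it kills every homologically trivial $z$ with $AJ(z)\in J_h^{2p-1}(Y)$. Such a $\lambda$ kills $A^p(Y)$.

Let $K\supset\mathbb C$ be an algebraically closed field. A smooth projective curve of genus $g$ over $K$ has *general moduli* if its classifying map $\operatorname{Spec}K\to M_{g,\mathbb C}$ is dominant.

**Theorem B.** *Let $C/K$ be a curve of genus $g\ge3$ with general moduli, with Jacobian $J$. For every admissible $\lambda:CH^p(Y)\to\mathbb Z$ there is a regular homomorphism $\phi_\lambda:A^{p+1}(C\times_KY_K)\to J(K)$ such that*
$$\phi_\lambda(a\times z)=\lambda(z)\,a\qquad\text{for all }a\in J(K),\ z\in CH^p(Y).$$

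The second result supplies infinitely many independent admissible functionals. Infinite rank of the Griffiths group is not enough for this, because the functionals must take values in $\mathbb Z$. In the next statement, "very general" means outside a countable union of locally closed analytic subsets of positive codimension.

**Theorem C.** *Let $Y\subset\mathbb P^4_{\mathbb C}$ be a very general hypersurface of degree $d\ge5$. Then*
$$G=AJ\big(CH^2(Y)_{\hom}\big)\subset J^3(Y)$$
*is a free abelian group. It has countably infinite rank if $d=5$, and it is zero if $d\ge6$.*

The new assertion here is freeness. We use two known results about $G\otimes\mathbb Q$:

* For $d=5$ it is infinite-dimensional (Clemens [Cl]; see also [Vo1, Theorem 4]).
* For $d\ge6$ it is zero (Green and Voisin; see [Gre, Theorem 0.1]).

The vanishing of $G$ itself for $d\ge 6$ was conjectured by Griffiths and Harris [GH], and I know of no earlier proof. Patel and Ravindra [PR] proved that the Griffiths group of such a hypersurface is torsion-free. That does not exclude a cycle of infinite order with a nonzero torsion Abel–Jacobi invariant.

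### Origin of the method

The starting point is the paper of Ayoub and Barbieri-Viale [ABV]. They regard $U\mapsto CH^r(U\times X)$ as a sheaf $CH^r_{/X}$ and apply to it two universal functors, $\pi_0$ and $\operatorname{Alb}$. These always exist, but their values need not be finitely generated. They identify $\pi_0(CH^r_{/Y})$ with the group $NS^r(Y)$ of cycles modulo algebraic equivalence [ABV, Theorem 3.1.4]. They then use the size of this group for the quintic to rule out the existence of an adjoint functor [ABV, §2.5].

We move this obstruction from $\pi_0$ to $\operatorname{Alb}$ by multiplying with a curve. The formula for the Albanese of a product suggests that $NS^2(Y)\otimes J$ should appear in $\operatorname{Alb}(CH^3_{/C\times Y})$. Theorem B produces the corresponding abelian quotients. Its proof is direct and does not need the motivic formalism.

Several other ideas are borrowed. Exterior products with a transcendental factor were used by Schoen [Sc] and by Rosenschon and Saito [RS]. Testing cycles against correspondences from low-dimensional cycles goes back to Nori [No]. Lemma 2.2 is an infinitesimal argument in the style of Green, Voisin and Nori. Section 4 was suggested by the use of ordinary reduction in Bloch and Esnault [BE], and the torus and real locus used there are familiar from mirror symmetry.

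Varieties are irreducible. We use resolution of singularities and the intersection theory of [Ful] freely.

## 2. Families of curves with general moduli

In this section $\pi:V\to B$ is a surjective morphism of smooth projective complex varieties. We assume that its general fibre is a connected curve of genus $g\ge3$ and that the moduli map $B\dashrightarrow M_g$ is dominant. Let $B^\circ\subset B$ be the open set over which $\pi$ is smooth.

**Lemma 2.1.** *For $b\in B^\circ$, the map $H_1(V_b,\mathbb Z)\to H_1(V,\mathbb Z)$ is zero. Consequently, every numerically trivial line bundle on $V$ is trivial on the geometric generic fibre of $\pi$.*

*Proof.* It suffices to prove the first assertion for one $b$. Let $H$ be the Hilbert scheme of tricanonically embedded stable curves of genus $g$, with universal curve $\mathcal C$. It is smooth and irreducible, and the singular curves form a normal crossing divisor [DM]. The monodromy group of the smooth curves is $\operatorname{Sp}_{2g}(\mathbb Z)$.

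The scheme of isomorphisms between smooth fibres of $\mathcal C$ and smooth fibres of $\pi$ dominates $H$. Spread out a closed point of its generic fibre. This gives a dense open set $H'\subset H$ of smooth curves, a finite étale cover $S\to H'$, and a morphism $f:\mathcal C_S\to V$ which maps each fibre isomorphically onto a smooth fibre of $\pi$.

Choose a smooth locally closed curve $D\subset H$ that meets the boundary transversally at a point $0$ representing an irreducible curve with one node, and such that $D\setminus\{0\}\subset H'$. Near the node the family over $D$ has equation $xy=t$. Fix $h\in D\setminus\{0\}$ close to $0$. The vanishing cycle $\delta\in H_1(\mathcal C_h,\mathbb Z)$ is nonseparating, hence primitive. Each $s\in S$ over $h$ gives a map
$$f_{s*}:H_1(\mathcal C_h,\mathbb Z)\to H_1(V,\mathbb Z).$$

We claim that $f_{s*}\delta=0$ for every such $s$. Let $D'\to D$ be the finite cover by a smooth curve that extends the component of $S\times_H(D\setminus\{0\})$ containing $s$. Then $s$ lies in a disc on which this cover is $t=\tau^e$. Let $\Sigma$ be the minimal resolution of $\mathcal C_{D'}$.

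The singularity $xy=\tau^e$ is resolved by a chain of rational curves. The loop $\delta$ is isotopic to the vanishing loop of any of the resulting nodes of the central fibre. So it bounds in $\Sigma$. The rational map $\Sigma\dashrightarrow V$ given by $f$ is defined outside finitely many points of the singular fibres. Removing finitely many points from a real four-manifold does not change $H_1$. This proves the claim.

The subgroup $\bigcap_s\ker f_{s*}$ is stable under $\pi_1(H',h)$, by path lifting. This group acts through all of $\operatorname{Sp}_{2g}(\mathbb Z)$, which is transitive on primitive vectors. The subgroup contains $\delta$, so it is all of $H_1(\mathcal C_h,\mathbb Z)$.

Finally, a numerically trivial line bundle on $V$ has torsion first Chern class. It therefore comes from a unitary character of $H_1(V,\mathbb Z)$, and so is trivial on every smooth fibre. The corresponding section of the relative Picard scheme over $B^\circ$ is zero. ∎

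**Lemma 2.2.** *There is a dense open set $U\subset B^\circ$ such that every holomorphic $3$-form on $V$ is, over $U$, the pullback of a $3$-form on $U$.*

*Proof.* Choose $U$ so that the Kodaira–Spencer map $\kappa:T_bB\to H^1(V_b,T_{V_b})$ is surjective for all $b\in U$. Fix $b\in U$, and put $\Gamma=V_b$ and $E=T_bB$. There is an exact sequence
$$0\to \textstyle\bigwedge^3E^*\otimes\mathcal O_\Gamma\to\Omega^3_V|_\Gamma\to\bigwedge^2E^*\otimes\Omega^1_\Gamma\to0 .$$
A $3$-form on $V$ thus gives an alternating map $\alpha:E\times E\to H^0(\Gamma,\Omega^1_\Gamma)$ which is killed by the connecting homomorphism. Explicitly,
$$\kappa(v_0)\,\alpha(v_1,v_2)-\kappa(v_1)\,\alpha(v_0,v_2)+\kappa(v_2)\,\alpha(v_0,v_1)=0\quad\text{in }H^1(\Gamma,\mathcal O_\Gamma).\tag{1}$$
Since $\pi_*\mathcal O_V=\mathcal O_B$, it is enough to show that $\alpha=0$.

For $x\in\Gamma$, evaluation at $x$ in a local coordinate defines elements
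$$\theta_x\in H^0((\Omega_\Gamma^1)^{\otimes2})^*=H^1(T_\Gamma),\qquad \epsilon_x\in H^0(\Omega^1_\Gamma)^*=H^1(\mathcal O_\Gamma).$$
They satisfy $\theta_x\cdot\omega=\omega(x)\epsilon_x$. The Schiffer variations $\theta_x$ span $H^1(T_\Gamma)$. Hence the subspaces $\kappa^{-1}(\mathbb C\theta_x)$ span $E$.

Take $v_i\in\kappa^{-1}(\mathbb C\theta_{x_i})$ for $i=1,2$. For any $x$, choose $v_0$ with $\kappa(v_0)=\theta_x$. Then (1) gives
$$\alpha(v_1,v_2)(x)\,\epsilon_x\in\mathbb C\epsilon_{x_1}+\mathbb C\epsilon_{x_2}.$$
As $g\ge3$, some nonzero holomorphic $1$-form vanishes at $x_1$ and $x_2$. If $x$ is not one of its zeros, then $\epsilon_x\notin\mathbb C\epsilon_{x_1}+\mathbb C\epsilon_{x_2}$. So $\alpha(v_1,v_2)$ vanishes at all but finitely many points, and is zero. ∎

## 3. Proof of Theorem B

Fix $Y$, $\lambda$, $K$ and $C$ as in the theorem. For a $K$-variety $W$ we write $W\times Y$ for $W\times_KY_K$. Put $X=C\times Y$.

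The idea is to spread a cycle on $X$ to a cycle on $V\times Y$, where $V$ is a complex variety fibred in curves. Applying $\lambda$ gives a linear form on the one-cycles of $V$. We represent this form by a line bundle and restrict the line bundle to $C$.

### 3.1. Models

A *model* of a smooth projective $K$-variety $W$ consists of a surjective morphism $V\to B$ of smooth projective complex varieties, a $\mathbb C$-embedding $\mathbb C(B)\subset K$, and an isomorphism $W\cong V\times_B\operatorname{Spec}K$. Write $j:W\to V$ for the projection. A divisor on $V$ is *vertical* if it does not meet $j(W)$. A model $V'$ *dominates* $V$ if there is a morphism $V'\to V$ compatible with the maps from $W$.

Classes on $V\times Y$ restrict to $W\times Y$: extend scalars to $K$ and pull back along $W\to V_K$. We use three standard facts.

**(a)** Any finite collection of classes on $W\times Y$ and line bundles on $W$ extends to some model.

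**(b)** Any finite collection of $\mathbb C$-morphisms from $W$ to projective complex varieties factors through one model. In particular, any two models are dominated by a third.

**(c)** Suppose that $\Xi\in CH^{p+1}(V\times Y)$ restricts to zero on $W\times Y$. Then on some dominating model its pullback has the form $\sum_k(i_k\times1)_*w_k$. Here the $i_k$ are inclusions of smooth connected vertical divisors $D_k$, and $w_k\in CH^p(D_k\times Y)$.

For (a) and (b), descend the data to a subfield of $K$ that is finitely generated over $\mathbb C$. Then spread out, and resolve singularities and indeterminacies away from the generic fibre. For (c), descend the rational equivalence as well. The class then vanishes over a dense open subset of the base. Blow up so that the complement of its preimage is a simple normal crossing divisor, and apply the localization sequence.

A class $\Xi\in CH^{p+1}(V\times Y)$ defines a homomorphism $\Xi_*:CH_1(V)\to CH^p(Y)$. For a morphism $h:V'\to V$ of smooth projective varieties, the projection formula gives
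$$((h\times1)^*\Xi)_*\gamma=\Xi_*h_*\gamma .\tag{2}$$

### 3.2. A relation between cycles and line bundles

Let $R\subset CH^{p+1}(X)\times\operatorname{Pic}(C)$ be the set of pairs $(\xi,a)$ with the following property. There are a model $V$ of $C$, a class $\Xi\in CH^{p+1}(V\times Y)$ extending $\xi$, and a line bundle $\mathcal L$ on $V$ extending $a$, such that
$$\lambda(\Xi_*\gamma)=\mathcal L\cdot\gamma\qquad\text{for all }\gamma\in CH_1(V).\tag{3}$$

By (2), the identity (3) is preserved by pullback. So $R$ is a subgroup, by (b). Taking $\Xi=c_1(\mathcal L)\times z$ shows that
$$(a\times z,\ \lambda(z)a)\in R\qquad\text{for all }a\in\operatorname{Pic}(C),\ z\in CH^p(Y).\tag{4}$$

**Lemma 3.1.** *If $(0,a)\in R$, then $a=0$.*

*Proof.* Choose $V,\Xi,\mathcal L$ satisfying (3). By (c) we may assume that $\Xi=\sum_k(i_k\times1)_*w_k$.

The integer $n_k=\lambda(w_{k*}[x])$ does not depend on the point $x\in D_k$, because $D_k$ is connected and $\lambda$ kills $A^p(Y)$. For $\gamma\in CH_1(V)$, the zero-cycle $i_k^*\gamma$ has degree $D_k\cdot\gamma$. Therefore
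$$\mathcal L\cdot\gamma=\sum_k\lambda(w_{k*}i_k^*\gamma)=\sum_kn_k\,(D_k\cdot\gamma).$$
So $\mathcal L(-\sum n_kD_k)$ is numerically trivial. It restricts to $a$ on $C$, and Lemma 2.1 gives $a=0$. ∎

This lemma is where the integrality of $\lambda$ is used. Its conclusion holds exactly, not just modulo torsion, and this will let us remove denominators below.

### 3.3. Families of cycles

Fix $c_0\in C(K)$. For $\xi\in CH^{p+1}(X)$ put
$$\xi^\circ=\xi-[C]\times\big(\xi|_{\{c_0\}\times Y}\big).$$
Define $Z^\circ$ in the same way for a family $Z\in CH^{p+1}(T\times_K X)$. Then $(Z^\circ)_t=(Z_t)^\circ$, and $Z^\circ$ restricts to zero on $T\times\{c_0\}\times Y$.

**Proposition 3.2.** *Let $T$ be a smooth projective $K$-variety and let $Z\in CH^{p+1}(T\times_KX)$. There are an integer $N\ge1$ and a line bundle $L$ on $T\times_KC$ such that*
$$(NZ_t^\circ,\ L_t)\in R\qquad\text{for every }t\in T(K).$$

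*Proof.* Descend $T$, $C$ and $Z^\circ$ to one subfield $\mathbb C(B)\subset K$. We obtain a model $M\to B$ of $T$, a model $V\to B$ of $T\times_KC$, a morphism $\pi:V\to M$ extending the projection, and a class $\mathcal Z\in CH^{p+1}(V\times Y)$ extending $Z^\circ$. Since $C$ has general moduli, $\pi$ satisfies the hypotheses of Section 2.

*Step 1: the correspondence $\mathcal Z$ produces no holomorphic $3$-forms on $V$.* Put $q=\dim Y-p$, and consider the map
$$\mathcal Z^*:H^{2q+1}(Y,\mathbb Q)\to H^3(V,\mathbb Q).$$
It is a morphism of Hodge structures up to a Tate twist. Let $\omega=\mathcal Z^*y$ be a class of type $(3,0)$ in its complexified image, viewed as a holomorphic form. By Lemma 2.2, $\omega=\pi^*\beta$ over a dense open subset of $M$.

By (b), the section $t\mapsto(t,c_0)$ extends to a morphism $\sigma:M'\to V$ from a model $M'$ of $T$. The class $(\sigma\times1)^*\mathcal Z$ restricts to zero on $T\times Y$. By (c) we may assume that it equals $\sum_k(i_k\times1)_*w_k$. Then
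$$\sigma^*\omega=\sum_k i_{k*}(w_k^*y).$$
A Gysin image from a divisor has no component of type $(3,0)$. Hence $\sigma^*\omega=0$, that is, $(\pi\sigma)^*\beta=0$. The map $\pi\sigma:M'\to M$ is dominant, so $\beta=0$ and $\omega=0$.

*Step 2: the form $\lambda\circ\mathcal Z_*$ is numerical.* By Step 1, the image of $\mathcal Z^*$ has only the types $(2,1)$ and $(1,2)$. So the image of the transpose
$$\mathcal Z_*:H^{2\dim V-3}(V,\mathbb Q)\to H^{2p-1}(Y,\mathbb Q)$$
has only the types $(p,p-1)$ and $(p-1,p)$. If $\gamma\in CH_1(V)$ is homologically trivial, it follows that
$$AJ(\mathcal Z_*\gamma)=\mathcal Z_*AJ(\gamma)\in J_h^{2p-1}(Y).$$
As $\lambda$ is admissible, $\lambda(\mathcal Z_*\gamma)=0$.

A numerically trivial one-cycle has a nonzero multiple that is homologically trivial. Indeed, the pairing between rational Hodge classes of degrees $2$ and $2\dim V-2$ is perfect, and those of degree $2$ are algebraic. Thus $\lambda\circ\mathcal Z_*$ factors through numerical equivalence. So there are $N\ge1$ and $\mathcal L\in\operatorname{Pic}(V)$ with
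$$N\lambda(\mathcal Z_*\gamma)=\mathcal L\cdot\gamma\qquad\text{for all }\gamma\in CH_1(V).\tag{5}$$

*Step 3: restriction to a member of the family.* Let $L$ be the restriction of $\mathcal L$ to $T\times_KC$, and let $t\in T(K)$. By (b), the map $C\cong\{t\}\times C\to V$ factors through a morphism $h:V'\to V$ from a model $V'$ of $C$. The class $N(h\times1)^*\mathcal Z$ extends $NZ_t^\circ$, and $h^*\mathcal L$ extends $L_t$. By (2) and (5), they satisfy (3). ∎

### 3.4. Definition of $\phi_\lambda$

Apply Proposition 3.2 with $T$ a curve, whose Jacobian we denote by $J_T$. The line bundle $L$ induces a homomorphism of abelian varieties $u:J_T\to J$. Since $R$ is a group,
$$\big(N(Z_*x)^\circ,\ u(x)\big)\in R\qquad\text{for all }x\in J_T(K).$$
If $Nx=0$, then $u(x)=0$ by Lemma 3.1. As the characteristic is zero, it follows that $u=Nv$ for a homomorphism of abelian varieties $v:J_T\to J$. Writing an arbitrary $x$ as $Nx'$, we obtain
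$$\big((Z_*x)^\circ,\ v(x)\big)=\big(N(Z_*x')^\circ,\ u(x')\big)\in R.\tag{6}$$

As the curve $T$ and the class $Z$ vary, the classes $Z_*x$ generate $A^{p+1}(X)$. So for each $\xi\in A^{p+1}(X)$ there is an $a\in J(K)$ with $(\xi^\circ,a)\in R$. It is unique by Lemma 3.1, and we define $\phi_\lambda(\xi)=a$.

This is a homomorphism. Since $(a\times z)^\circ=a\times z$, formula (4) gives $\phi_\lambda(a\times z)=\lambda(z)a$.

### 3.5. Regularity

Given $(T,t_0)$ and $Z$, put $w(t)=\phi_\lambda(Z_t-Z_{t_0})$. We must show that $w$ is a morphism. This is a local question on $T$, and changing $t_0$ only translates $w$. By compactifying an affine open set and extending $Z$, we may assume that $T$ is projective. If $T$ is a curve, then $w$ is a morphism by (6).

In general, Proposition 3.2 and Lemma 3.1 give $Nw(t)=[L_t\otimes L_{t_0}^{-1}]$. So $Nw$ is a morphism. Let $T'$ be the connected component containing $(t_0,0)$ of
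$$\{(t,y)\in T\times J:\ Ny=Nw(t)\}.$$
It is a finite étale cover of $T$.

Let $(t,y)\in T'(K)$. Choose a smooth projective curve $D$ and a morphism $D\to T'$ whose image contains $(t_0,0)$ and $(t,y)$. On $D$, both $w\circ\mathrm{pr}_T$ and $\mathrm{pr}_J$ are morphisms, the first by the case of curves. Their difference is killed by $N$, so it is constant. It vanishes over $(t_0,0)$, so $y=w(t)$.

Thus $T'\to T$ has degree one and $T'$ is the graph of $w$. So $w$ is a morphism, and Theorem B is proved. ∎

## 4. Proof of Theorem C

Fix $d\ge5$. Let $\mathcal U$ be the space of smooth hypersurfaces of degree $d$ in $\mathbb P^4$, and let $\mathcal Y\to\mathcal U$ be the universal family. Let $\mathbb H$ be the local system with fibres $H^3(Y_s,\mathbb Z)$.

By Lefschetz theory [Vo2, Chapters 1–3], these fibres are torsion-free and unimodular. They are generated by the vanishing cycles $\delta$, which are all conjugate up to sign. The monodromy group contains the transvections $x\mapsto x\pm\langle x,\delta\rangle\delta$. This has two consequences.

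* **(M1)** For every prime $\ell$, the local system $\mathbb H/\ell$ is irreducible. Indeed, a nonzero invariant subspace pairs nontrivially with some $\delta$. It therefore contains that $\delta$, and hence all of them.
* **(M2)** A subgroup of finite index in the monodromy group has no nonzero invariant vector in $\mathbb H_{\mathbb Q}$. Indeed, it contains a nontrivial power of each transvection.

A one-cycle on $Y_s$ is homologically trivial exactly when it has degree zero. For a smooth variety $S$ over $\mathcal U$, a class $\mathcal Z\in CH^2(\mathcal Y_S)$ of degree zero on the fibres has a normal function $\nu_{\mathcal Z}(s)=AJ(\mathcal Z_s)$. This is a holomorphic section of the family of intermediate Jacobians. Every holomorphic section $\nu$ has a class $[\nu]\in H^1(S,\mathbb H)$.

We identify $J^3(Y_s)_{\rm tors}$ with $H^3(Y_s,\mathbb Q)/H^3(Y_s,\mathbb Z)$. It pairs with $H_3(Y_s,\mathbb Z)$, with values in $\mathbb Q/\mathbb Z$.

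### 4.1. A constraint on torsion normal functions

Let $B$ be a smooth affine curve with a morphism to $\mathcal U$, and let $\overline B$ be its smooth completion. A *compactification* of $\mathcal Y_B$ will mean a smooth projective variety $V$ over $\overline B$ with $V_B=\mathcal Y_B$. In the next two lemmas, $V$ is a compactification and $\mathcal Z\in CH^2(V)$ has degree zero on the fibres over $B$.

**Lemma 4.1.** *Suppose that $[\nu_{\mathcal Z}]\in H^1(B,\mathbb H)$ is torsion. Then $m\mathcal Z-E$ is homologically trivial on $V$ for some $m\ge1$ and some cycle $E$ supported on $V\setminus V_B$. If $V\setminus V_B$ has normal crossings at a point $P$, then $E$ can be chosen to avoid $P$.*

*Proof.* As $B$ is an affine curve, the Leray spectral sequence identifies $H^1(B,\mathbb H)$ with the classes in $H^4(V_B,\mathbb Z)$ that vanish on the fibres. Under this identification the class of $\mathcal Z$ is $[\nu_{\mathcal Z}]$ [Vo2, §8.2]. So $[\mathcal Z]$ vanishes in $H^4(V_B,\mathbb Q)$.

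Let $\widetilde D_k$ be resolutions of the components of $V\setminus V_B$. By [De, Corollaire 8.2.8], the rational class $[\mathcal Z]$ lies in the Gysin image of $\bigoplus_k H^2(\widetilde D_k,\mathbb Q)$. By semisimplicity of polarizable Hodge structures, it is the image of a Hodge class. By the Lefschetz $(1,1)$ theorem, it is the image of a $\mathbb Q$-divisor. Clearing denominators and torsion gives $m$ and $E$.

In the normal crossing case, the normalizations of the components are smooth above $P$. So we can choose the $\widetilde D_k$ with only finitely many points above $P$. Divisors on $\widetilde D_k$ can be moved off these points by linear equivalence. ∎

**Lemma 4.2.** *Suppose that $\nu_{\mathcal Z}$ is torsion and that $V\setminus V_B$ has normal crossings at $P$. Then $P$ has an analytic neighbourhood $\Omega$ such that, for all but finitely many $b\in B$ and every integral topological $3$-cycle $\Theta$ in $Y_b\cap\Omega$,*
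$$\langle\nu_{\mathcal Z}(b),\Theta\rangle=0\quad\text{in }\mathbb Q/\mathbb Z.$$

*Proof.* By the moving lemma, represent $\mathcal Z$ by a cycle avoiding $P$. Take $m$ and $E$ as in Lemma 4.1, with $E$ avoiding $P$. Let $\Sigma$ be the union of the supports of $\mathcal Z$ and $E$. Let $\Omega$ be a ball around $P$ disjoint from $\Sigma$.

There is an exact sequence of mixed Hodge structures
$$0\to H^3(V)\to H^3(V\setminus\Sigma)\xrightarrow{\ \rm res\ }H^4_\Sigma(V)\to H^4(V).$$
Here $H^4_\Sigma(V)$ is free on the components of $\Sigma$ and has type $(2,2)$. By exactness and strictness, there are classes
$$\eta\in H^3(V\setminus\Sigma,\mathbb Q),\qquad \eta^F\in F^2H^3(V\setminus\Sigma,\mathbb C),$$
both with residue $\mathcal Z-E/m$. Their difference comes from $H^3(V,\mathbb C)$.

Let $b\in B$ be such that $Y_b$ contains no component of $\Sigma$. The restrictions $\eta_b$ and $\eta_b^F$ to $Y_b\setminus\Sigma$ have residue $\mathcal Z_b$. This cycle is homologically trivial, so it is also the residue of an integral class $\eta_b^{\mathbb Z}$.

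We use the description of the Abel–Jacobi map by extensions of mixed Hodge structures [Ja, §9]. Up to a sign convention, it says that $\nu_{\mathcal Z}(b)$ is represented by $\eta_b^F-\eta_b^{\mathbb Z}\in H^3(Y_b,\mathbb C)$. Since $\nu_{\mathcal Z}(b)$ is torsion,
$$\eta_b^F-\eta_b^{\mathbb Z}\in\alpha+F^2H^3(Y_b,\mathbb C)$$
for a rational class $\alpha$ representing it.

Let $I$ be the image of $H^3(V,\mathbb Q)$ in $H^3(Y_b,\mathbb Q)$. The class
$$\beta=\eta_b-\eta_b^{\mathbb Z}-\alpha\in H^3(Y_b,\mathbb Q)$$
lies in $I_{\mathbb C}+F^2$. The quotient $H^3(Y_b,\mathbb Q)/I$ is pure of weight $3$, so it has no nonzero rational class in $F^2$. Hence $\beta\in I$.

The cycle $\Theta$ bounds in the ball $\Omega\subset V\setminus\Sigma$. So both $\eta_b$ and $\beta$ vanish on it. It follows that $\langle\alpha,\Theta\rangle=-\langle\eta_b^{\mathbb Z},\Theta\rangle\in\mathbb Z$. ∎

### 4.2. A primitive vanishing torus

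Let $F$ be a form of degree $d$ that defines a smooth hypersurface and has all its coefficients real and positive. Let $\Lambda_F$ be the pencil
$$Y_t:\quad X_0X_1X_2X_3X_4^{d-4}=tF.$$

**Lemma 4.3.** *Let $B\to\Lambda_F\cap\mathcal U$ be a nonconstant morphism from a smooth affine curve. There are a compactification $V$ of $\mathcal Y_B$ and a normal crossing point $P$ of $V\setminus V_B$ with the following property. Every neighbourhood of $P$ contains, for infinitely many $b\in B$, a $3$-cycle of $Y_b$ whose class in $H_3(Y_b,\mathbb Z)$ is primitive.*

*Proof.* Put $x_i=X_i/X_4$ for $0\le i\le3$, and $f(x)=F(x,1)$. Then $f(0)>0$. Near the origin use the holomorphic coordinates $u_0=x_0/f(x)$ and $u_i=x_i$ for $i=1,2,3$. In a small polydisc, $Y_t$ has equation $u_0u_1u_2u_3=t$.

For small positive radii $r_i$ with $r_0r_1r_2r_3=|t|$, consider the $3$-torus
$$\Theta_t=\{u\in Y_t:\ |u_i|=r_i\text{ for all }i\}.$$
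Its homology class does not depend on the radii, and is locally constant in $t$.

*The class is primitive.* We may assume that $t$ is real and positive. On the closed simplex $\{X_i\ge0\}\subset\mathbb P^4(\mathbb R)$ the form $F$ is positive. The monomial $X_0X_1X_2X_3X_4^{d-4}$ vanishes on the whole boundary of this simplex, because $d\ge5$. Therefore
$$Q_t=Y_t\cap\mathbb R_{>0}^4$$
is compact. It is a regular level set in $\mathbb R^4_{>0}$, so it is a closed oriented $3$-manifold.

Near the origin, $Q_t$ is the locus where all $u_i$ are real and positive. So it meets $\Theta_t$ only at $u=(r_0,r_1,r_2,r_3)$. In the coordinates $\log u_1,\log u_2,\log u_3$ on $Y_t$, the tangent spaces of $Q_t$ and $\Theta_t$ there are $\mathbb R^3$ and $i\mathbb R^3$. Hence $Q_t\cdot\Theta_t=\pm1$.

*Construction of $V$.* Choose $b_0\in\overline B$ over $t=0$, and a local coordinate $\tau$ at $b_0$ with $t=\tau^e$. In $\mathbb P^4\times\overline B$, blow up the subscheme $\{X_0=0\}\times(e-1)b_0$, which is empty if $e=1$. Near $(0,b_0)$ its ideal is $(u_0,\tau^{e-1})$. In the chart $u_0=w\tau^{e-1}$, the closure of $\mathcal Y_B$ has equation
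$$wu_1u_2u_3=\tau .$$
It is smooth at the origin $P$ of the chart, and its fibre has normal crossings there. Resolve the singularities of this closure without changing its smooth locus. This gives $V$.

For small $\tau\neq0$, the torus $|w|=|u_1|=|u_2|=|u_3|=|\tau|^{1/4}$ in the fibre over $\tau$ is one of the tori $\Theta_t$. It shrinks to $P$ as $\tau\to0$. ∎

### 4.3. The very general hypersurface

Call $(S,\mathcal Z)$ a *spread* if $S$ is a variety étale over $\mathcal U$, the class $\mathcal Z\in CH^2(\mathcal Y_S)$ has degree zero on the fibres, and all these data are defined over $\overline{\mathbb Q}$. There are countably many spreads. A very general point $o\in\mathcal U(\mathbb C)$, with $Y=Y_o$, has the following three properties.

1. The point $o$ lies on no proper closed subvariety defined over $\overline{\mathbb Q}$.
2. We have $J^3_h(Y)=0$.
3. If $(S,\mathcal Z)$ is a spread, $s\in S(\mathbb C)$ lies over $o$, and $\nu_{\mathcal Z}(s)=0$, then $\nu_{\mathcal Z}=0$.

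Property 2 goes back to Griffiths [Gri]. At a very general point, the Hodge substructure defining $J_h^3$ is monodromy invariant. It is proper because $h^{3,0}\ne0$, so it is zero by irreducibility. Property 3 holds because a nonzero normal function vanishes on a proper analytic subset.

Every cycle on $Y$ is algebraically equivalent to one defined over the algebraic closure of $\overline{\mathbb Q}(o)$. By property 2, $AJ$ kills algebraically trivial cycles. Hence
$$G=\{\nu_{\mathcal Z}(s):\ (S,\mathcal Z)\text{ a spread},\ s\text{ over }o\}.\tag{7}$$
In particular $G$ is countable.

By taking components of fibre products, we can realize finitely many elements of $G$ on the same pointed variety $(S,s)$. By property 1, replacing $S$ by a dense open subset defined over $\overline{\mathbb Q}$ removes no point over $o$.

**Step 1: $G$ is torsion-free.** Let $\ell$ be a prime and let $x=\nu_{\mathcal Z}(s)\in G[\ell]$. Property 3 gives $\ell\nu_{\mathcal Z}=0$. So $\nu_{\mathcal Z}$ is a locally constant section of $\frac1\ell\mathbb H/\mathbb H$.

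Shrink $S$ so that it is finite étale over a dense open set $\mathcal U'\subset\mathcal U$. Transport along a loop in $\mathcal U'$ carries $x$ to $\nu_{\mathcal Z}(s')$ for some $s'$ over $o$. This element lies in $G$ by (7). Since $\pi_1(\mathcal U')\to\pi_1(\mathcal U)$ is surjective, $G[\ell]$ is monodromy invariant.

Suppose that $G[\ell]\ne0$. Then $G[\ell]=J^3(Y)[\ell]$ by (M1). Realize all its elements by finitely many spreads $(S,\mathcal Z_i)$ on the same $(S,s)$. The sections $\nu_{\mathcal Z_i}$ then exhaust the $\ell$-torsion of every fibre over $S$.

Forms with positive real coefficients are Zariski dense, so we may choose such a form $F$ in the image of $S$. Let $B$ be a component of the preimage of $\Lambda_F$ in $S$. Take $V$ and $P$ from Lemma 4.3, and extend the restrictions of the $\mathcal Z_i$ from $\mathcal Y_B$ to $V$.

Apply Lemma 4.2 to each $\mathcal Z_i$. We find a point $b$ and a primitive class $\Theta\in H_3(Y_b,\mathbb Z)$ that pairs to zero with all of $J^3(Y_b)[\ell]$. This says that $\Theta$ is divisible by $\ell$, a contradiction.

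**Step 2: every subgroup of $G$ of finite rank is finitely generated.** Let $x_i=\nu_{\mathcal Z_i}(s)$, for $1\le i\le k$, be elements of $G$ realized on the same $(S,s)$. Let $G'$ be the group of $x\in G$ that have a positive multiple in $\sum\mathbb Zx_i$. It suffices to show that $G'$ is finitely generated.

Let $x\in G'$, and write $nx=\nu_{\mathcal Z}(s)$ with $n\geq 1$ and $\mathcal Z\in\sum\mathbb Z\mathcal Z_i$. The solutions of $ny=\nu_{\mathcal Z}$ in the family of intermediate Jacobians form a finite unramified covering of $S(\mathbb C)$. We claim that $\pi_1(S,s)$ fixes the point $x$ of this covering.

Write $x=\nu_{\mathcal Z'}(s')$ for a spread $(S',\mathcal Z')$. We may take $S'$ finite étale over a dense open subset of $S$, with $s'\mapsto s$. By property 3, $n\nu_{\mathcal Z'}=\nu_{\mathcal Z}$ on $S'$. Every loop in $S$ is homotopic to a loop in that open subset. So each point in the orbit of $x$ is a value of $\nu_{\mathcal Z'}$ at a point over $s$, and therefore lies in $G$. It differs from $x$ by $n$-torsion, so it equals $x$ by Step 1. This proves the claim.

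Thus $x$ extends to a holomorphic section $\nu_x$ over all of $S$ that has a positive multiple in $\sum\mathbb Z\nu_{\mathcal Z_i}$. Such an extension is unique: by property 3 the difference of two of them is a torsion section, and it vanishes at $s$. So $x\mapsto\nu_x$ is additive.

Choose a general line through $o$, and let $B$ be the component containing $s$ of its preimage in $S$. By Zariski's theorem on general lines, the image of $\pi_1(B)$ has finite index in $\pi_1(\mathcal U)$. Consider the homomorphism
$$G'\to H^1(B,\mathbb H),\qquad x\mapsto[\nu_x|_B].$$
Its target is finitely generated, so it is enough to show that it is injective.

Suppose that $x$ is in the kernel, and take $n$ and $\mathcal Z$ as above. Then $[\nu_{\mathcal Z}|_B]=0$. By Lemma 4.1, some multiple $m\mathcal Z_s$ with $m\geq 1$ is the restriction of a homologically trivial cycle on a compactification $V$ of $\mathcal Y_B$. So $mnx$ lies in the image of $J^3(V)\to J^3(Y)$. This map is zero by (M2). Hence $x$ is torsion, and $x=0$ by Step 1.

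**Conclusion.** Pontryagin's criterion [Fuc, Theorem 19.1] states that a countable torsion-free abelian group is free if all its subgroups of finite rank are free. By Steps 1 and 2, $G$ is free. Its rank is given by the theorems of Clemens and of Green and Voisin quoted in the introduction. ∎

## 5. Proof of Theorem A and the Corollary

Choose a complex quintic $Y_1$ that satisfies Theorem C and properties 1 and 2 of §4.3. Let $z_1,z_2,\dots$ be one-cycles of degree zero whose Abel–Jacobi invariants form a basis of $G$.

The quotient $CH^2(Y_1)/CH^2(Y_1)_{\hom}$ is infinite cyclic, so $CH^2(Y_1)_{\hom}$ is a direct summand of $CH^2(Y_1)$. Compose a projection onto it with $AJ$ and then with the coordinate functions of $G$. This gives homomorphisms
$$\lambda_i:CH^2(Y_1)\to\mathbb Z,\qquad\lambda_i(z_j)=\delta_{ij}.$$
They are admissible because $J_h^3(Y_1)=0$.

Let $K$ be an algebraic closure of $\mathbb C(M_g)$. Let $C_1/K$ be the corresponding curve, with Jacobian $J_1$. By Theorem B,
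$$\Phi_m=(\phi_{\lambda_1},\dots,\phi_{\lambda_m}):A^3(C_1\times_KY_{1,K})\to J_1^m(K)$$
is regular and satisfies
$$\Phi_m\Big(\sum_{i=1}^m a_i\times z_i\Big)=(a_1,\dots,a_m).\tag{8}$$

Now let $(Y,C)$ be as in Theorem A. The $K$-point $(Y_1,C_1)$ and the $\mathbb C$-point $(Y,C)$ both lie over the generic point of the $\mathbb Q$-variety $\mathbb P^{125}\times M_g$. Both $K$ and $\mathbb C$ are algebraically closed and have transcendence degree $2^{\aleph_0}$ over its function field. So they are isomorphic over that field.

Such an isomorphism carries $Y_{1,K}$ to $Y$ and $C_1$ to $C$. Chow groups, algebraic equivalence and regularity are preserved by isomorphisms of the ground field. We obtain regular homomorphisms $\Phi_m$ on $A^3(C\times Y)$ and one-cycles $z_i$ of degree zero on $Y$ satisfying (8).

The map $a\mapsto a\times z_i$ is induced by the correspondence $\Delta_C\times z_i$, which is homologically trivial. So the cycles in (8) have zero Abel–Jacobi invariant. They form a divisible group, and Walker's map sends this group into the finite kernel of an isogeny. Hence Walker's map kills them too. By (8), $\Phi_m$ is surjective on the kernel of Walker's map.

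The target of a universal regular homomorphism would surject onto $J^m$ for every $m$. This is impossible for an abelian variety, and Theorem A follows. ∎

*Proof of the Corollary.* The cases $r\in\{1,2,n\}$ are the known results recalled in the introduction. Let $3\le r\le n-1$, and put $X'=C\times Y\times\mathbb P^{n-4}$. The projective bundle formula gives a surjection $A^r(X')\to A^3(C\times Y)$ induced by a correspondence. Its composite with $\Phi_m$ is a surjective regular homomorphism to $J^m$, for every $m$. So $A^r(X')$ has no universal regular homomorphism. ∎

**Remark.** The construction uses Hodge theory and transcendental moduli. It does not decide Murre's question over $\overline{\mathbb Q}$ or in positive characteristic.
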